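\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[]{Optimal regularity in time of particle trajectories for Euler flows with bounded vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how smooth the particle trajectories of an incompressible Euler flow with bounded vorticity are. In every dimension they belong to the Gevrey class of order $2$, which improves the order $3$ obtained by Gamblin in 1994. The new exponent is optimal: for a generic Yudovich solution in the plane, almost every trajectory lies in no smaller Gevrey class on any time interval, and so it is nowhere analytic. More generally, we find the optimal growth of the time derivatives for each modulus of continuity of the vorticity. It follows that a modulus forces analyticity exactly when it satisfies the Dini condition. The upper bounds come from the regularization argument of Colombo and De Rosa, applied to time increments of arbitrary order.
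\end{abstract}

\maketitle

\textbf{Keywords:} Euler equations, Yudovich solutions, particle trajectories, time regularity, Gevrey classes.

\textbf{2020 Mathematics Subject Classification:} 35Q31 35B65 76B03.

\section{Introduction}
Let $d\geq 2$ and let $I$ be an open interval containing $0$. We study the Euler equations
\begin{equation}\label{euler}
\left\{\begin{array}{l}
\partial_t u+\div(u\otimes u)+\nabla p=0\\
\div u=0
\end{array}\right.\qquad\mbox{in } I\times\R^d
\end{equation}
for the velocity $u$ and the pressure $p$ of an ideal fluid. The vorticity is the matrix $\omega=Du-Du^T$, identified with the scalar $\partial_1u^2-\partial_2u^1$ when $d=2$. If $\omega$ is bounded, then $u$ is log-Lipschitz in space, and the trajectory of the particle with label $a\in\R^d$ is the unique solution of
\begin{equation}\label{flow}
\partial_tX(t,a)=u(t,X(t,a)),\qquad X(0,a)=a.
\end{equation}

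The trajectories are far smoother than the field which generates them. For $C^{1,\alpha}$ velocities, Chemin \cite{Ch92} proved that they are $C^\infty$, and Serfati \cite{Se95} and Gamblin \cite{Ga94} that they are analytic. Other proofs of analyticity were given in \cite{Sh12,FZ14,CVW15}, and we refer to \cite{KMS23} for a survey. At the other end of the scale, Isett \cite{Is23} obtained finitely many derivatives for H\"older velocities; see \cite{Cha26} for a related estimate with viscosity.

Between these two regimes lie the planar solutions of Yudovich \cite{Yu63}, whose vorticity belongs to $L^1\cap L^\infty$. This is the classical setting for global well-posedness, and by the recent preprints \cite{Cho26,Co26} uniqueness may fail if the vorticity is only in every finite $L^p$. Gamblin \cite{Ga94} showed that the trajectories of Yudovich solutions are of Gevrey order $3$, that is $|\partial_t^kX|\leq C^k(k!)^3$. Sueur \cite{Su11} reached the same exponent in domains with analytic boundary. As far as we know, this exponent has not been lowered since, and it has remained open whether the trajectories are in fact analytic.

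Our first theorem answers both questions. Multiplying the vorticity by a constant only rescales time, so we normalize the data and set
$$
\Y:=\big\{\omega_0:\R^2\to\R\ :\ \|\omega_0\|_{L^1}\leq1,\ \|\omega_0\|_{L^\infty}\leq1\big\}.
$$
With the $L^1$ distance, $\Y$ is a complete metric space.

\begin{theorem}\label{t:main}
For $\omega_0\in\Y$, let $X$ be the flow of the Yudovich solution with initial vorticity $\omega_0$.
\begin{itemize}
\item[$(i)$] There is an absolute constant $C$ such that
$$
|\partial_t^kX(t,a)|\leq C^k(k!)^2\qquad\mbox{for all } k\geq1,\ t\in\R,\ a\in\R^2.
$$
\item[$(ii)$] If $\omega_0$ belongs to a suitable residual subset of $\Y$, then for almost every $a\in\R^2$ and every rational $t$
$$
\limsup_{k\to\infty}\left(\frac{|\partial_t^kX(t,a)|}{(k!)^2}\right)^{1/k}>0.
$$
In particular, almost every trajectory fails to be of Gevrey order $s<2$ on every time interval.
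\end{itemize}
\end{theorem}

The same method describes the whole transition from bounded to H\"older vorticity. We call \emph{modulus} a nondecreasing concave function $\mu:(0,\infty)\to(0,1]$ which equals $1$ on $[1,\infty)$. We do not require $\mu(0^+)=0$. We write $C^\mu$ for the space of bounded functions with $|f(x)-f(y)|\leq C\mu(|x-y|)$, and we put
\begin{equation}\label{Lambda}
\mu_j:=\mu(2^{-j}),\qquad \Lambda_k:=\sum_{j=0}^k\mu_j .
\end{equation}
The choice $\mu\equiv1$ gives $C^\mu=L^\infty$ and $\Lambda_k=k+1$. By a \emph{solution} we mean a Yudovich solution if $d=2$, and a distributional solution $u\in L^\infty(I;H^1(\R^d))$ of \eqref{euler} with bounded vorticity if $d\geq3$.

\begin{theorem}\label{t:second}
Let $\mu$ be a modulus.
\begin{itemize}
\item[$(i)$] Let $d\geq2$ and let $u$ be a solution with $\omega\in L^\infty(I;C^\mu)$. For every compact interval $J\subset I$ there is $C>0$ such that
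\begin{equation}\label{upper}
|\partial_t^kX(t,a)|\leq C^k\,k!\,\Lambda_k^k\qquad\mbox{for all } k\geq1,\ t\in J,\ a\in\R^d.
\end{equation}
When $d=2$ it suffices to assume that $\omega_0\in L^1\cap C^\mu$.
\item[$(ii)$] Let $d=2$ and suppose that $\Lambda_k\to\infty$. There is a compactly supported $\omega_0\in C^\mu$, smooth outside the origin, such that
\begin{equation}\label{lower}
\limsup_{k\to\infty}\frac1{\Lambda_k}\left(\frac{|\partial_t^kX(0,a)|}{k!}\right)^{1/k}>0\qquad\mbox{for almost every } a\in\R^2.
\end{equation}
\end{itemize}
\end{theorem}

The sequence $\Lambda_k$ is bounded if and only if $\int_0^1\mu(r)\,dr/r<\infty$. Hence \emph{all planar flows with initial vorticity in $L^1\cap C^\mu$ have analytic trajectories if and only if $\mu$ is a Dini modulus}. If $\mu(r)$ is comparable to $|\log r|^{s-2}$ near $0$, with $1<s\leq2$, the optimal Gevrey order is $s$. In $(ii)$, a vorticity which is singular at one point destroys analyticity for almost every particle, including those in the irrotational region. The upper bound holds in all dimensions, while we prove its optimality only in the plane.\\

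The upper bounds rest on the device by which Colombo and De Rosa \cite{CD20} transfer regularity from space to time. They compare the solution with its spatial regularization at a scale $\delta$, and then choose $\delta$ in terms of the time increment. To reach increments of every order, we let the regularized velocity evolve by \eqref{euler} and continue its flow to complex times. For this continuation we use the Cauchy invariants, as in \cite{FZ14}, and a holomorphic ordinary differential equation in a Banach space, as in \cite{Se95,Sh12}. We choose a norm in which singular integrals cost nothing and each product costs one factor $\Lambda_N$, where $\delta=2^{-N}$. The regularized flow is then holomorphic in a disc of radius $c/\Lambda_N$, and on the real diameter it differs from $X$ by a power of $\delta$. For the $k$-th derivative the dominant scale turns out to be $N\sim k$.

For the lower bounds we superpose about $k$ dyadic rings, whose strains add up to $\Lambda_k$ at the origin. This way of producing a large strain comes from Bahouri and Chemin \cite{BC94} and from Bourgain and Li \cite{BL15}. Inside the rings we place two much smaller vortices, which act on distant particles through their quadratic interaction. Under the strain, this interaction develops a pole at a complex time of size $1/\Lambda_k$. To turn this picture into a proof, we use that $\partial_t^kX(0,a)$ is a polynomial in $\omega_0$, and we compute one of its coefficients exactly. The conclusion follows from the Remez inequality and from a category argument for polynomials, in the spirit of Mazur and Orlicz \cite{MO34}.

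\section{Notations and technical preliminaries}
We denote by $B_r$ the open ball of radius $r$ centered at the origin, and by $|E|$ the Lebesgue measure of $E$. We fix a standard mollifier $\rho_\delta$ and write $f_\delta=f*\rho_\delta$. The norm of $C^\mu$ is
$$
\|f\|_{C^\mu}:=\|f\|_{L^\infty}+\sup_{x\neq y}\frac{|f(x)-f(y)|}{\mu(|x-y|)}.
$$
By concavity $\mu(r)/r$ is nonincreasing. Therefore $\mu(r)\geq\min\{r,1\}$ and $\mu_j/2\leq\mu_{j+1}\leq\mu_j$. Since $\mu_j$ is nonincreasing, we also have
\begin{equation}\label{Lambda_prop}
1\leq\Lambda_n\leq n+1,\qquad \Lambda_n\leq(1+n/k)\Lambda_k\qquad\mbox{for } n\geq0,\ k\geq1.
\end{equation}

A solution with $\omega\in L^\infty(I;C^\mu)$ satisfies $\partial_tu=-\mathbb P(u\cdot\nabla u)$, where $\mathbb P$ is the Leray projector, and
$$
M:=\sup_{t\in I}\big(\|u(t)\|_{L^\infty}+\|Du(t)\|_{L^2}+\|\omega(t)\|_{C^\mu}\big)<\infty.
$$
We use the following classical facts, for which we refer to \cite{MB02,BCD11}.
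\begin{itemize}
\item[(F1)] The datum $u(t_0)*\rho_\delta$ generates a smooth solution $v$ which vanishes at spatial infinity, with $Dv$ continuous in time with values in every $H^s$. It can be continued, in both time directions, as long as $\|Dv\|_{L^\infty}$ stays bounded.
\item[(F2)] Yudovich solutions are global and unique, and $\omega(t)=\omega_0\circ X(t,\cdot)^{-1}$. The maps $X(t,\cdot)$ preserve the measure. They and their inverses are H\"older continuous, uniformly for $t$ in bounded sets.
\item[(F3)] If $\omega_0^n\to\omega_0$ in $\Y$, the flows converge locally uniformly and $\omega^n(t)\to\omega(t)$ in $L^1$. Thus $S_t:\omega_0\mapsto\omega(t)$ is a homeomorphism of $\Y$.
\end{itemize}

In the plane we use the variable $z=x_1+ix_2$ and the operators $\partial=\partial_z$, $\bar\partial=\partial_{\bar z}$. We let $\Delta^{-1}$ be the convolution with $\frac1{2\pi}\log|z|$, and we set
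$$
\{\psi,F\}:=\nabla^\perp\psi\cdot\nabla F=2i\,(\bar\partial\psi\,\partial F-\partial\psi\,\bar\partial F).
$$
A function has \emph{weight} $q\in\mathbb Z$ if $F(e^{i\varphi}z)=e^{iq\varphi}F(z)$ for all $\varphi$. The operator $\Delta^{-1}$ preserves weights and the bracket adds them.

Let $\omega_0\in C_c^\infty(\R^2)$, and write the Taylor series at $t=0$ of the vorticity and of the flow as $\sum_{n\geq1}\omega_nt^{n-1}$ and $a+\sum_{k\geq1}X_k(a)t^k$. Then $\omega_1=\omega_0$ and
\begin{equation}\label{rec}
(n-1)\,\omega_n=-\sum_{n'+n''=n}\{\Delta^{-1}\omega_{n'},\omega_{n''}\}.
\end{equation}
With $u_n:=\nabla^\perp\Delta^{-1}\omega_n$, an induction based on \eqref{flow} gives
\begin{equation}\label{Xk}
kX_k(a)=u_k(a)+\mathcal N_k(a).
\end{equation}
Here each component of $\mathcal N_k(a)$ is a universal linear combination of products of at least two factors. Each factor is a spatial derivative, of order $\geq0$, of a component of some $u_n$ at $a$, and in each product the indices $n$ add up to $k$. In particular $X_k(a)=X_k[\omega_0](a)$ is a homogeneous polynomial of degree $k$ in $\omega_0$. Formulas \eqref{rec} and \eqref{Xk} define it for complex valued data too.

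\section{Proof of the main theorems}
We begin with the approximation of a trajectory by holomorphic curves.

\begin{proposition}\label{p:approx}
Let $u$ be a solution with $\omega\in L^\infty(I;C^\mu)$, let $J\subset I$ be compact and let $\beta:=\frac1{d+1}$. There are $c,C>0$, depending only on $d$, $M$ and $\min\{1,\dist(J,\R\setminus I)\}$, with the following property. For all $t_0\in J$, $a\in\R^d$ and integers $N\geq0$ there is a holomorphic map $x_N$ from the disc $\{|t|<\tau_N\}$, $\tau_N:=c/\Lambda_N$, to $\C^d$ such that $|x_N|\leq C$ and
\begin{equation}\label{approx}
|X(t_0+t,a)-X(t_0,a)-x_N(t)|\leq C2^{-\beta N}\qquad\mbox{for } t\in(-\tau_N,\tau_N).
\end{equation}
\end{proposition}

\begin{proof}
After translating time and relabeling the particles we may take $t_0=0$. Let $\delta=2^{-N}$, let $v$ be the smooth solution with datum $u_\delta(0)$, and let $Z$ be its flow. Put $A:=DZ-\Id$ and $B:=\partial_tA$.

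\emph{Step 1: continuation of $A$.} Since $\partial_t^2Z$ is minus the pressure gradient at $Z$, the field $DZ^T\partial_t^2Z$ is a gradient. Hence $DZ^TB-B^TDZ$ does not depend on time. Differentiating also the identity $\det DZ=1$, we obtain
\begin{equation}\label{cauchy}
B-B^T=\omega_\delta(0)+B^TA-A^TB,\qquad \tr B=\tr\big((\Id-\adj(\Id+A))B\big).
\end{equation}
We write this as $(B-B^T,\tr B)=(\omega_\delta(0),0)+Q(A,B)$. The map $Q$ is linear in $B$ and polynomial in $A$, and $Q(0,B)=0$.

A vector field $V$ with $DV\in L^2$ satisfies $\Delta V^j=\partial_j\div V+\sum_l\partial_l(\partial_lV^j-\partial_jV^l)$. Thus $DV=\mathcal T(DV-DV^T,\div V)$ for a matrix $\mathcal T$ of double Riesz transforms. Taking $V=\partial_tZ$ we find
$$
B=B_0+\mathcal L(A)B,\qquad B_0:=\mathcal T(\omega_\delta(0),0),\qquad \mathcal L(A)B:=\mathcal TQ(A,B).
$$
Let $E_N$ be the complex Banach space of Appendix \ref{a:algebra}. By Lemma \ref{l:algebra} we have $\|B_0\|_{E_N}\leq C$. By the same lemma there is $c_*=c_*(d)>0$ such that
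$$
\|A\|_{E_N}<c_*/\Lambda_N\quad\Longrightarrow\quad \|A\|_{L^\infty}\leq\tfrac12\quad\mbox{and}\quad\|\mathcal L(A)\|_{E_N\to E_N}\leq\tfrac12 .
$$
On this ball, $\Phi(A):=(\Id-\mathcal L(A))^{-1}B_0$ is holomorphic and bounded by $C$. By the Cauchy estimates, its Lipschitz constant on the ball of half the radius is at most $C\Lambda_N$. If $c$ is small, Picard iteration therefore gives a holomorphic solution of
$$
\partial_tA=\Phi(A),\qquad A(0)=0,
$$
on $\{|t|<\tau_N\}$, with values in the smaller ball. We also require $c<\dist(J,\R\setminus I)$.

For large $s$, the curve $DZ-\Id$ is of class $C^1$ with values in $H^s\subset E_N$. By uniqueness, it coincides with the holomorphic solution for real $|t|<\tau_N$, as long as $v$ exists. From $Dv\circ Z=B(\Id+A)^{-1}$ we get
\begin{equation}\label{Dv}
\|Dv(t)\|_{L^2}\leq C,\qquad \|Dv(t)\|_{L^\infty}\leq C\Lambda_N.
\end{equation}
By (F1), $v$ exists on the whole of $(-\tau_N,\tau_N)$.

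\emph{Step 2: continuation of $Z$.} Write $\mathcal T=D\mathcal K$, where $\mathcal K$ is the convolution with a kernel homogeneous of degree $1-d$. Since $|Q(A,B)|\leq C|A||B|$, for complex $|t|<\tau_N$ we have $\|Q(A,B)\|_{L^1}\leq C$ and $\|Q(A,B)\|_{L^\infty}\leq C\Lambda_N$. For real $t$,
$$
\partial_tZ=u_\delta(0)+\mathcal KQ(A,B),
$$
because the two sides have the same gradient and vanish at infinity. The right-hand side is holomorphic in $t$ and bounded by $C\Lambda_N$. Hence $x_N(t):=Z(t,a)-a$ extends to the disc, with $|x_N|\leq C\Lambda_N\tau_N\leq C$.

\emph{Step 3: comparison with $u$.} The difference $w:=u-v$ satisfies $\|w(0)\|_{L^2}\leq C\delta$ and
$$
\partial_tw=-\mathbb P(u\cdot\nabla w+w\cdot\nabla v).
$$
Both $\partial_tw$ and $Dw$ are bounded in $L^2$, so we may test this equation with $w$. By \eqref{Dv} and Gronwall's lemma, $\|w(t)\|_{L^2}\leq C\delta$ for $|t|<\tau_N$. Moreover $\|Dw\|_{L^{2d}}\leq C\Lambda_N$, by the Calder\'on--Zygmund inequality for $u$ and by \eqref{Dv} for $v$. The Gagliardo--Nirenberg inequality gives
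$$
\|w\|_{L^\infty}\leq C\|w\|_{L^2}^\beta\|Dw\|_{L^{2d}}^{1-\beta}\leq C\delta^\beta\Lambda_N.
$$
Finally $|\partial_t(X-Z)|\leq\|w\|_{L^\infty}+C\Lambda_N|X-Z|$, and a second use of Gronwall's lemma yields \eqref{approx}.
\end{proof}

From now until the end of Proposition \ref{p:pert} we work in the plane. The next lemma is the exact computation behind the lower bounds.

\begin{lemma}\label{l:coeff}
Let $m\geq1$, $k=m+2$ and $0<\ell<r$. Let $f\in C_c^\infty(B_r\setminus\overline{B_\ell})$ have weight $2$. Let $g,h\in C_c^\infty(B_1)$ have disjoint supports, and weights $-2(m+1)$ and $0$ respectively. For $0<\eta\leq\ell$ and $|a|\geq r$, denote by $Y(\eta,a)\in\C^2$ the coefficient of $y_1^my_2y_3$ in
$$
X_k\big[y_1f+y_2\,g(\cdot/\eta)+y_3\,h(\cdot/\eta)\big](a).
$$
Then $Y(\cdot,a)$ is a polynomial of degree at most $8k$, and its coefficient of $\eta^4$ has modulus
\begin{equation}\label{coeff}
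\frac{\sqrt2\,|4\sigma|^m\,|\Gamma|}{4\pi^2k(k-1)|a|^3},
\end{equation}
where
$$
\sigma:=\frac1{8\pi}\int_{\R^2}\frac{f(z)}{z^2}\,dx,\qquad
\Gamma:=\int_{\R^2}\int_{\R^2}\Big(\frac{z-z'}{\bar z-\bar z'}\Big)^{m+1}g(z)h(z')\,dx\,dx' .
$$
\end{lemma}

\begin{proof}
We consider nonzero multi-indices $\nu=(\nu_1,\nu_2,\nu_3)$ with $\nu_1\leq m$ and $\nu_2,\nu_3\leq1$. Let $\omega_\nu$ and $u_\nu$ be the coefficients of $y^\nu$ in $\omega_{|\nu|}$ and $u_{|\nu|}$. By \eqref{rec}, $\omega_\nu$ has the even weight
$$
q(\nu):=2\nu_1-2(m+1)\nu_2,\qquad\mbox{and}\qquad |q(\nu)|+2\leq2k.
$$
We also put $b(\nu):=\nu_2+\nu_3$.

\emph{Step 1: separation of the two scales.} The recursion \eqref{rec} does not enlarge supports. Thus
$$
\omega_\nu(z)=F_\nu(z)+G_\nu(z/\eta),
$$
where $F_\nu$ is supported in $B_r\setminus\overline{B_\ell}$, $G_\nu$ is supported in $B_1$, and both have weight $q(\nu)$. In $B_\ell$ the function $\Delta^{-1}F_\nu$ is harmonic of weight $q(\nu)$. It therefore agrees with a multiple $H_\nu$ of $z^{|q(\nu)|}$ or of $\bar z^{|q(\nu)|}$. Outside $B_1$, the function $\Delta^{-1}G_\nu$ agrees with a harmonic function $H^*_\nu$ on $\R^2\setminus\{0\}$. This function is homogeneous of degree $-|q(\nu)|$, or a multiple of $\log|z|$ if $q(\nu)=0$. The maps $F_\nu\mapsto H_\nu$ and $G_\nu\mapsto H_\nu^*$ are linear and do not involve $\eta$. By scaling, \eqref{rec} becomes
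\begin{align}
(|\nu|-1)G_\nu&=-\sum_{\nu'+\nu''=\nu}\Big(\{\Delta^{-1}G_{\nu'},G_{\nu''}\}+\eta^{|q(\nu')|-2}\{H_{\nu'},G_{\nu''}\}\Big),\label{recG}\\
(|\nu|-1)F_\nu&=-\sum_{\nu'+\nu''=\nu}\Big(\{\Delta^{-1}F_{\nu'},F_{\nu''}\}+\eta^{|q(\nu')|+2}\{H^*_{\nu'},F_{\nu''}\}\Big).\label{recF}
\end{align}
The only nonzero terms with $|\nu|=1$ are $F_{(1,0,0)}=f$, $G_{(0,1,0)}=g$ and $G_{(0,0,1)}=h$. If $q(\nu')=0$, then $H_{\nu'}$ is constant and the last bracket in \eqref{recG} vanishes. Since all weights are even, no negative power of $\eta$ occurs. Hence $F_\nu$ and $G_\nu$ are polynomials in $\eta$.

\emph{Step 2: degrees and orders of vanishing.} We claim that
\begin{itemize}
\item[(a)] $F_\nu=0$ if $\nu_1=0$; if $b(\nu)=0$, then $G_\nu=0$ and $F_\nu$ is independent of $\eta$;
\item[(b)] if $b=b(\nu)\geq1$, then $\deg G_\nu\leq2\nu_1+2k(2b-2)$ and $\deg F_\nu\leq2\nu_1+2k(2b-1)$;
\item[(c)] $F_\nu$ is divisible by $\eta^2$ if $\nu_3=1$, and by $\eta^6$ if $\nu_2=1$.
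\end{itemize}
We argue by induction on $|\nu|$, and (a) is immediate.

For (b), the terms without a power of $\eta$ clearly obey the bounds. In the last term of \eqref{recG}, the exponent is $2\nu_1'-2$ if $b(\nu')=0$, which is admissible. Otherwise $b(\nu')=b(\nu'')=1$, and the degree is at most $2k+(2\nu_1'+2k)+2\nu_1''=2\nu_1+4k$. In the last term of \eqref{recF} the exponent is at most $2k$. This gives degree at most $2\nu_1'+2k(2b-1)$ if $b(\nu'')=0$, and at most $2\nu_1+4k$ if $b(\nu')=b(\nu'')=1$.

In (c), the first assertion follows from the factor $\eta^{|q(\nu')|+2}$. For the second, the only term not covered by the inductive hypothesis is the last one of \eqref{recF} with $\nu_2'=1$. It vanishes unless $\nu_1''\geq1$. In that case $\nu_1'\leq m-1$, so that $|q(\nu')|\geq4$. This proves the claim.

For $|a|\geq r$ we have
\begin{equation}\label{far}
u_\nu(a)=\nabla^\perp\Delta^{-1}F_\nu(a)+\eta^{|q(\nu)|+2}\,\nabla^\perp H^*_\nu(a),
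\end{equation}
and likewise for the derivatives of $u_\nu$. These quantities are independent of $\eta$ if $b(\nu)=0$. If $b=b(\nu)\geq1$, they are polynomials of degree at most $2\nu_1+2k(2b-1)$, divisible by $\eta^2$. If $\nu_2=1$ they are divisible by $\eta^4$, and by $\eta^6$ when in addition $\nu_1<m$. By \eqref{Xk}, it follows that $Y(\cdot,a)$ is a polynomial of degree at most $2m+6k\leq8k$.

Consider one of the products which $\mathcal N_k$ contributes to $Y$. Exactly one of its factors has $\nu_2=1$. If that factor has $\nu_1<m$, it is divisible by $\eta^6$. If it has $\nu_1=m$, then it has $\nu_3=0$, since it is not the only factor. Another factor then has $\nu_3=1$, and the product is divisible by $\eta^4\eta^2$. So $\mathcal N_k$ does not contribute to the coefficient of $\eta^4$.

Let $\nu^*=(m,1,1)$, which has weight $-2$, and let $G^0_\nu$ be the value of $G_\nu$ at $\eta=0$. Expanding the logarithmic kernel, we see that the exterior potential of $G^0_{\nu^*}$ is $-\frac{\gamma}{8\pi}z^{-2}$, where $\gamma:=\int G^0_{\nu^*}z^2\,dx$. By \eqref{Xk}, \eqref{far} and (c), the coefficient of $\eta^4$ in $Y$ is
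\begin{equation}\label{Y4}
-\frac{\gamma}{8\pi k}\,\nabla^\perp(z^{-2})(a),\qquad\mbox{which has modulus}\quad\frac{\sqrt2\,|\gamma|}{4\pi k|a|^3}.
\end{equation}

\emph{Step 3: computation of $\gamma$.} At $\eta=0$, the last term of \eqref{recG} survives only if $|q(\nu')|=2$ and, by (c), $b(\nu')=0$. This forces $\nu'=(1,0,0)$. The expansion of the logarithmic kernel gives $H_{(1,0,0)}=-\sigma z^2$. Setting $L:=\{\sigma z^2,\cdot\}=-4i\sigma z\bar\partial$, we obtain
$$
G^0_{(j,1,0)}=\frac{L^jg}{j!},\qquad G^0_{(j,0,1)}=\frac{L^jh}{j!},
$$
and
$$
(m+1)G^0_{\nu^*}=LG^0_{(m-1,1,1)}-\sum_{j+l=m}\frac{\{\Delta^{-1}L^jg,L^lh\}+\{\Delta^{-1}L^lh,L^jg\}}{j!\,l!}.
$$
We multiply by $z^2$ and integrate. The first term disappears because $Lz^2=0$. For the others we use
$$
-\int\{\psi,F\}z^2\,dx=4i\int Fz\,\bar\partial\psi\,dx,\qquad \bar\partial\Delta^{-1}F(z)=\frac1{4\pi}\int\frac{F(z')}{\bar z-\bar z'}\,dx',
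$$
and we find
$$
(m+1)\gamma=\frac i\pi\sum_{j+l=m}\frac1{j!\,l!}\iint\frac{z-z'}{\bar z-\bar z'}\,L^jg(z)\,L^lh(z')\,dx\,dx'.
$$
The supports of $g$ and $h$ are disjoint, so we can move all derivatives onto the kernel. On functions of $\zeta=z-z'$, the operator $z\partial_{\bar z}+z'\partial_{\bar z'}$ acts as $\zeta\partial_{\bar\zeta}$. The binomial formula and the identity $(\zeta\partial_{\bar\zeta})^m(\zeta/\bar\zeta)=(-1)^mm!\,(\zeta/\bar\zeta)^{m+1}$ give
$$
(m+1)\gamma=\frac i\pi(-4i\sigma)^m\,\Gamma.
$$
Together with \eqref{Y4}, this proves \eqref{coeff}.
\end{proof}

We now return to real data. Any smooth vorticity can be modified in an arbitrarily small ball so as to make a high derivative of most trajectories large.

\begin{proposition}\label{p:pert}
Assume that $\Lambda_k\to\infty$. For every integer $n\geq1$ there is $c_n>0$ with the following property. Given a real $\bar\omega\in C_c^\infty(\R^2)$ and $r>0$, for every sufficiently large $k$ there is a real $P\in C_c^\infty(B_r\setminus\{0\})$ such that $\|P\|_{C^\mu}\leq1$ and
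\begin{equation}\label{pert}
\big|\big\{a\in B_n\ :\ |X_k[\bar\omega+P](a)|\leq(c_n\Lambda_k)^k\big\}\big|<\frac1n.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\pi r^2<\frac1{2n}$. Fix a nonnegative $\chi\in C_c^\infty((\frac12,1))$ which does not vanish identically, and an integer $j_0\geq0$ with $2^{-j_0}\leq r$. For large $k$, let $m=k-2$, $\ell=2^{-k-1}$ and
$$
f:=\kappa\sum_{j=j_0}^k\mu_j\,\chi(2^j|z|)\,\frac z{\bar z},\qquad g:=\chi(|z|)\Big(\frac{\bar z}z\Big)^{m+1},\qquad h:=\chi(8k|z|),
$$
where $\kappa>0$ is a small absolute constant. For $s\in(0,1]$ we set $\eta=\ell s$ and
$$
g_s:=\frac{\kappa\eta}k\,g(\cdot/\eta),\qquad h_s:=\frac{\kappa\eta}k\,h(\cdot/\eta).
$$
The summands of $f$ have disjoint supports. The increment of the $j$-th one between $x$ and $x'$ is at most $C\mu_j\min\{1,2^j|x-x'|\}\leq C\mu(|x-x'|)$. The functions $g_s,h_s$ and their gradients are bounded by $C\kappa$. We can therefore fix $\kappa$ so that $f$, $g_s$ and $h_s$ have $C^\mu$ norm at most $\frac15$.

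\emph{Step 1: a large coefficient.} In the notation of Lemma \ref{l:coeff},
$$
4\sigma=\kappa\int_0^1\chi(\xi)\frac{d\xi}\xi\ \sum_{j=j_0}^k\mu_j\geq c\Lambda_k
$$
for large $k$, because $\Lambda_k\to\infty$. The integrand of $\Gamma$ equals $\chi(|z|)h(z')\exp\big(2i(m+1)\arg(1-z'/z)\big)$. On its support $|z'/z|\leq\frac1{4k}$, so the phase is at most $\frac\pi4$ in absolute value. Hence $|\Gamma|\geq ck^{-2}$.

Fix $a\in B_n\setminus B_r$. The coefficient of $y_1^my_2y_3$ in $X_k[y_1f+y_2g_s+y_3h_s](a)$ is
$$
\widetilde Y(s):=(\kappa\ell s/k)^2\,Y(\ell s,a).
$$
This is a polynomial in $s$ of degree at most $9k$. By \eqref{coeff} and \eqref{Lambda_prop}, its coefficient of $s^6$ has modulus at least
$$
c\,n^{-3}k^{-6}\ell^6(c\Lambda_k)^{k-2}\geq(c'\Lambda_k)^k.
$$
Here $c'$ is an absolute constant, and the inequality holds for $k$ large, independently of $a$. Let $\eps:=(4n|B_n|)^{-1}$. By Lemma \ref{l:remez},
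\begin{equation}\label{goods}
|\widetilde Y(s)|>(c'\Lambda_k)^k(c_0\eps)^{9k}
\end{equation}
for all $s\in(0,1]$ outside a set of measure at most $\eps$.

\emph{Step 2: real perturbations.} For $\lambda\in[0,1]^5$ define
$$
P_{s,\lambda}:=\lambda_1\operatorname{Re}f+\lambda_2\operatorname{Im}f+\lambda_3\operatorname{Re}g_s+\lambda_4\operatorname{Im}g_s+\lambda_5h_s .
$$
This function is real, belongs to $C_c^\infty(B_r\setminus\{0\})$, and has $C^\mu$ norm at most $1$. The polynomial $\lambda\mapsto X_k[\bar\omega+P_{s,\lambda}](a)$ has degree at most $k$. Its homogeneous part of degree $k$ is $\Pi(\lambda):=X_k[P_{s,\lambda}](a)$, which does not involve $\bar\omega$. Now
$$
\Pi(y_1,iy_1,y_2,iy_2,y_3)=X_k[y_1f+y_2g_s+y_3h_s](a),
$$
and $\Pi$ has at most $(k+1)^5\leq32^k$ monomials. So one of its coefficients has modulus at least $32^{-k}|\widetilde Y(s)|$.

Put $c_n:=c'(c_0\eps)^{10}/32$. If $s$ satisfies \eqref{goods}, Lemma \ref{l:remez} shows that the inequality
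\begin{equation}\label{bad}
|X_k[\bar\omega+P_{s,\lambda}](a)|\leq(c_n\Lambda_k)^k
\end{equation}
holds for a set of $\lambda$ of measure at most $\eps$. Thus, for each $a\in B_n\setminus B_r$, the pairs $(s,\lambda)$ satisfying \eqref{bad} have measure at most $2\eps$. By Fubini's theorem there is a pair for which the labels $a\in B_n\setminus B_r$ satisfying \eqref{bad} have measure at most $2\eps|B_n|=\frac1{2n}$. Since $|B_r|<\frac1{2n}$, we obtain \eqref{pert}.
\end{proof}

\subsection{Proof of Theorem \ref{t:second}}
\subsubsection{The upper bound}\label{s:upper}
Fix $k\geq1$ and $a\in\R^d$. We apply Proposition \ref{p:approx} on a compact interval $J'\subset I$ which contains $J$ in its interior, and we let $t_0\in J'$. The map $x_{n+1}-x_n$ is bounded by $C$ on the disc of radius $\tau_{n+1}$, and by $C2^{-\beta n}$ on its real diameter. By Lemma \ref{l:two}, it is bounded by $C2^{-\beta'n}$ on the disc of half that radius, with $\beta':=\beta\beta_0$. We write $x_N=x_0+\sum_{n<N}(x_{n+1}-x_n)$. The Cauchy estimates and \eqref{Lambda_prop} give, for $|t|\leq\tau_N/4$,
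\begin{equation}\label{xNk}
|x_N^{(k)}(t)|\leq C^kk!\sum_{n\geq0}2^{-\beta'n}\Lambda_n^k\leq C^kk!\,\Lambda_k^k\sum_{n\geq0}2^{-\beta'n}\Big(1+\frac nk\Big)^k\leq C^kk!\,\Lambda_k^k .
\end{equation}
In the last step we used that $1+\xi\leq C2^{\beta'\xi/2}$ for $\xi\geq0$. The constants depend neither on $k$ nor on $N$.

Let $D_h^k$ be the forward difference of order $k$ and step $h>0$ in time. If $kh\leq\tau_N/4$, we compare $X$ with $x_N$ by means of \eqref{approx} and \eqref{xNk}, and we get
$$
|D^k_hX(t_0,a)|\leq C2^k2^{-\beta N}+C^kk!\,\Lambda_k^k\,h^k .
$$
We now tie the scale to the increment by choosing $N=\lceil(k+1)\beta^{-1}\log_2(1/h)\rceil$. Since $\tau_N\geq c/(N+1)$, the condition $kh\leq\tau_N/4$ holds for small $h$. The first term on the right is at most $C2^kh^{k+1}$, and so
$$
\limsup_{h\to0}\ \sup_{t_0\in J'}h^{-k}|D_h^kX(t_0,a)|\leq C^kk!\,\Lambda_k^k .
$$
These difference quotients converge to $\partial_t^kX(\cdot,a)$ in the sense of distributions. As $k$ is arbitrary, the trajectory is smooth and satisfies \eqref{upper}. The constant depends only on the quantities listed in Proposition \ref{p:approx}.

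\subsubsection{The Cauchy problem in the plane}
Let $\omega_0\in L^1\cap C^\mu$ and $T>0$. By (F2), there is $\theta\in(0,1]$ such that $\omega(t)$ is bounded in $C^{\tilde\mu}$ for $|t|<T$, where $\tilde\mu(r):=\mu(r^\theta)$ is again a modulus. Since $\tilde\mu_j\leq\mu_{\lfloor\theta j\rfloor}$, the corresponding sums satisfy $\tilde\Lambda_k\leq(1+\theta^{-1})\Lambda_k$. The previous step, applied to $\tilde\mu$, completes the proof of $(i)$.

\subsubsection{A family of open sets}\label{s:open}
For $\omega_0\in\Y$ we keep the notation $X_k[\omega_0](a)=\partial_t^kX(0,a)/k!$. By Section \ref{s:upper} with $\mu\equiv1$, each time derivative of the flow is bounded uniformly on $\Y$. Together with (F3) and the Arzel\`a--Ascoli theorem, this shows that $\omega_0\mapsto X_k[\omega_0](a)$ is continuous on $\Y$ for all $k$ and $a$.

Let now $\mu$ be a modulus with $\Lambda_k\to\infty$. For $n,N\geq1$ we define
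\begin{gather*}
\mathcal E_{n,k}(\omega_0):=\big\{a\in B_n:|X_k[\omega_0](a)|\leq(c_n\Lambda_k)^k\big\},\\
\mathcal U_{n,N}:=\big\{\omega_0\in\Y:|\mathcal E_{n,k}(\omega_0)|<1/n\mbox{ for some }k\geq N\big\}.
\end{gather*}
By Fatou's lemma, $|\mathcal E_{n,k}(\omega_0)|$ is upper semicontinuous in $\omega_0$. Hence each $\mathcal U_{n,N}$ is open.

Every $\omega_0\in\bigcap_{n,N}\mathcal U_{n,N}$ satisfies \eqref{lower}. Indeed, a label $a\in B_n$ for which the upper limit in \eqref{lower} vanishes lies in $\mathcal E_{n,k}(\omega_0)$ for all large $k$. Infinitely many of these sets have measure less than $1/n$, so such labels fill a subset of $B_n$ of measure at most $1/n$. It remains to let $n\to\infty$.

\subsubsection{The lower bound}
Enumerate the sets $\mathcal U_{n,N}$ as $\mathcal U_1,\mathcal U_2,\dots$. We choose inductively radii $r_j\downarrow0$, with $r_1=\frac12$, and real functions $P_j\in C_c^\infty(B_{r_j}\setminus\{0\})$ with $\|P_j\|_{C^\mu}\leq1$. Given $P_1,\dots,P_{j-1}$ and $r_j$, Proposition \ref{p:pert} provides $P_j$ such that $P_1+\dots+P_j\in\mathcal U_j$. We then take $r_{j+1}<r_j/2$ so small that two conditions hold. First, $B_{r_{j+1}}$ does not meet the support of $P_j$. Second, $\mathcal U_j$ contains the closed ball of $\Y$ with center $P_1+\dots+P_j$ and radius $\pi r_{j+1}^2$.

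The supports of the $P_j$ are disjoint and shrink to the origin. Hence all partial sums, as well as $\omega_0:=\sum_jP_j$, belong to $\Y$. Moreover $\omega_0$ is smooth outside the origin, and $\|\omega_0\|_{C^\mu}\leq2$. Since $\|\omega_0-(P_1+\dots+P_j)\|_{L^1}\leq\pi r_{j+1}^2$, we have $\omega_0\in\mathcal U_j$ for every $j$. By Section \ref{s:open}, this proves $(ii)$.\qed

\subsection{Proof of Theorem \ref{t:main}}
Here $\mu\equiv1$, so that $k!\leq\Lambda_k^k=(k+1)^k\leq e^{k+1}k!$.

\subsubsection{Gevrey regularity}
For data in $\Y$ we have $I=\R$, and $M$ is bounded by an absolute constant. Thus $(i)$ is a particular case of Section \ref{s:upper}.

\subsubsection{Generic optimality}
The functions $\bar\omega\in\Y\cap C_c^\infty(\R^2\setminus\{0\})$ with $\|\bar\omega\|_{L^1}<1$ are dense in $\Y$. Take such a function and a small $r>0$, and let $P$ be given by Proposition \ref{p:pert} with $k\geq N$. The supports of $\bar\omega$ and $P$ are disjoint, and $\|P\|_{L^1}\leq\pi r^2$. Hence $\bar\omega+P$ belongs to $\Y$, and so to $\mathcal U_{n,N}$. This shows that the open sets $\mathcal U_{n,N}$ are dense. By (F3), the set
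$$
\mathcal R:=\bigcap_{t\in\mathbb Q}\ \bigcap_{n,N\geq1}S_t^{-1}(\mathcal U_{n,N})
$$
is residual in $\Y$. Let $\omega_0\in\mathcal R$ and $t\in\mathbb Q$. By uniqueness,
$$
\partial_t^kX(t,a)=k!\,X_k[S_t\omega_0](X(t,a)).
$$
The datum $S_t\omega_0$ satisfies \eqref{lower}, and $X(t,\cdot)$ preserves the measure. Therefore the inequality in $(ii)$ holds at time $t$ for almost every $a$. We conclude by discarding a countable union of null sets.\qed

\appendix
\section{A family of Banach algebras}\label{a:algebra}
Let $\Delta_j$, $j\geq-1$, be the inhomogeneous Littlewood--Paley blocks, as in \cite[Chapter 2]{BCD11}. For an integer $N\geq0$ we define
$$
w_{-1}:=1,\qquad w_j:=\mu_j\quad\mbox{if }0\leq j\leq N,\qquad w_j:=2^{N-j}\mu_N\quad\mbox{if }j>N.
$$
Then $w_j/2\leq w_{j+1}\leq w_j$ and $\sum_jw_j\leq3\Lambda_N$. The space $E_N$ consists of the complex valued functions, scalar or matrix valued, for which
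$$
\|f\|_{E_N}:=\|f\|_{L^2}+\sup_{j\geq0}w_j^{-1}\|\Delta_jf\|_{L^\infty}<\infty .
$$
Since $w_j\geq2^{-j}$ for $j\geq0$, it contains $H^s$ for $s\geq\frac d2+1$.

\begin{lemma}\label{l:algebra}
Let $\mathcal R$ be a Riesz transform and let $\delta=2^{-N}$. There is $C$, depending only on $d$, such that
\begin{gather*}
\|f\|_{L^\infty}\leq C\Lambda_N\|f\|_{E_N},\qquad \|fg\|_{E_N}\leq C\Lambda_N\|f\|_{E_N}\|g\|_{E_N},\\
\|\mathcal Rf\|_{E_N}\leq C\|f\|_{E_N},\qquad \|f_\delta\|_{E_N}\leq C\big(\|f\|_{L^2}+\|f\|_{C^\mu}\big).
\end{gather*}
\end{lemma}

\begin{proof}
By Bernstein's inequality, $\|\Delta_jf\|_{L^\infty}\leq Cw_j\|f\|_{E_N}$ holds for $j=-1$ too. Summing over $j$ gives the first estimate, and the same bound for all partial sums of the blocks. It also gives the $L^2$ part of the second estimate. By Bony's decomposition, for $j\geq0$,
$$
\|\Delta_j(fg)\|_{L^\infty}\leq C\Big(\Lambda_Nw_j+\sum_{l\geq\max\{j-4,-1\}}w_l^2\Big)\|f\|_{E_N}\|g\|_{E_N}.
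$$
As $w_l$ is nonincreasing, the last sum is at most $Cw_j\sum_lw_l\leq C\Lambda_Nw_j$. This proves the second estimate.

The third holds because $\mathcal R$ is bounded on $L^2$ and, uniformly in $j\geq0$, on bounded functions with spectrum in the $j$-th annulus.

For the fourth, the kernel of $\Delta_j$ has zero mean when $j\geq0$, and $\mu(|y|)\leq(1+2^j|y|)\mu_j$. Hence $\|\Delta_jf_\delta\|_{L^\infty}\leq C\mu_j\|f\|_{C^\mu}$. For $j>N$ we use instead
$$
\|\Delta_jf_\delta\|_{L^\infty}\leq C2^{-j}\|\nabla f_\delta\|_{L^\infty}\leq C2^{N-j}\mu_N\|f\|_{C^\mu}.\qedhere
$$
\end{proof}

\section{Holomorphic functions and polynomials}
The first lemma is a case of the classical two-constants theorem.

\begin{lemma}\label{l:two}
There is an absolute constant $\beta_0\in(0,1)$ with the following property. Let $G$ be holomorphic on $\{|t|<\tau\}$, with $|G|\leq1$ there and $|G|\leq\eps\leq1$ on $(-\tau,\tau)$. Then $|G(t)|\leq\eps^{\beta_0}$ for $|t|\leq\tau/2$.
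\end{lemma}

\begin{proof}
Apply the maximum principle to the subharmonic function $\log|G|$ in each half disc. At points with $|t|\leq\tau/2$, the harmonic measure of the diameter is bounded below by an absolute constant.
\end{proof}

The second relies on the Remez inequality of Brudnyi and Ganzburg \cite{BG73}. If $p$ is a real polynomial of degree at most $N$ on $\R^n$, and $E\subset[0,1]^n$ has positive measure, then
\begin{equation}\label{BG}
\sup_{[0,1]^n}|p|\leq\Big(\frac{4n}{|E|}\Big)^N\sup_E|p| .
\end{equation}

\begin{lemma}\label{l:remez}
There is an absolute constant $c_0>0$ with the following property. Let $n\leq5$ and $N\geq1$. Let $p:\R^n\to\C^2$ be a polynomial of degree at most $N$ which has a coefficient of modulus at least $K>0$. Then, for every $\eps\in(0,1)$,
$$
\big|\big\{y\in[0,1]^n:|p(y)|\leq K(c_0\eps)^N\big\}\big|\leq\eps .
$$
\end{lemma}

\begin{proof}
The real or the imaginary part $\tilde p$ of one component of $p$ has a coefficient of modulus at least $K/2$. We apply, in each variable, Bernstein's bound on the growth of a polynomial off an interval. It gives $|\tilde p|\leq C^N\sup_{[0,1]^n}|\tilde p|$ on the complex unit polydisc. By the Cauchy estimates, $K/2\leq C^N\sup_{[0,1]^n}|\tilde p|$. If the set in the statement had measure larger than $\eps$, then \eqref{BG} would give $1/2\leq(20\,Cc_0)^N$. This is false when $c_0$ is small.
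\end{proof}

\end{document}
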